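\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\comp}{\mathrm{comp}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Global uniqueness in inverse backscattering]{The limits of
linearization, and global uniqueness in inverse backscattering for
constant and generic sound speeds}
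\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal range of exponents in the strong form of the
linearization theorem of Stefanov and Uhlmann, and we remove the smallness
assumptions from its application to acoustic backscattering. In any dimension
$n\ge2$, the backscattering data determine the convex hull of the
inhomogeneity. In particular, a medium with no backscattering is homogeneous.
A generic sound speed is determined by its data among all sufficiently regular
speeds, near to it or not. If it has no caustics, we also get a global
conditional H\"older estimate. The uniqueness results hold for potentials as
well, which answers a question of Rakesh and Uhlmann.
\end{abstract}

\maketitle

\section{Introduction}
A stable linearization gives local information about a non-linear inverse
problem. Stefanov and Uhlmann \cite[Theorem~2]{SU09} showed that this remains
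true when the linear estimate loses derivatives, provided that a certain
interpolation exponent $\mu$ is larger than $1/2$; see also \cite{MS}. They
applied this to the recovery of a sound speed $c$ in $\R^3$ from
backscattering data, and obtained H\"older stability when both speeds are close
to $1$ in $C^k$, $k\gg1$. We study here how far the abstract theorem extends,
and what can be said about backscattering when the two speeds are not close.

The first question has a short answer. Strong local stability holds for
$\mu\ge1/2$ under the assumptions of \cite{SU09}, and for $\mu\ge1/3$ if the
map is smooth. Both thresholds are optimal, see Theorem~\ref{thm_abs}.

Our main results concern the second question. We prove that the backscattering
data determine the convex hull of $\supp(c-1)$, so that they vanish only for
$c\equiv1$ (Theorem~\ref{thm_supp}). We then show that each speed in a dense
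$G_\delta$ set is determined among \emph{all} speeds of a fixed finite
regularity, $H^4$ in $\R^3$ (Theorem~\ref{thm_gen}). There are no smallness,
sign or non-trapping assumptions. For $c\equiv1$, and for generic $c$ without
caustics, we get H\"older stability with any exponent less than $1$, the second
speed being only a priori bounded (Theorem~\ref{thm_stab}). We do not prove
uniqueness for every pair of speeds. That problem remains open.

For the acoustic equation, uniqueness and stability were known near a constant
speed \cite{SU97,Wang,SU09}, and uniqueness when the two indices of refraction
differ by an affine function on a ball \cite{GL}. For potentials, local
uniqueness near generic ones is proved in \cite{ER,St92,MU}. Those results do
not exclude a second, distant potential with the same data. Global results
required that the two potentials be ordered \cite{St90}, or that their
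difference have controlled angular derivatives \cite{RU}. Rakesh and Uhlmann
\cite[\S1.2]{RU} asked whether a smooth compactly supported potential with zero
backscattering must vanish; see \cite[\S1.3]{RU} for a gap in an earlier claim
of general uniqueness. Theorem~\ref{thm_pot} gives a positive answer. The work
closest to our support theorem is that of Hu, Zhang, Zheng and Zou \cite{HZZZ}.
Using imaginary frequencies and real directions, they recover the convex
support of a bounded potential that has a fixed sign near the boundary of that
support. A subset of the convex hull is found from one frequency in \cite{HKS}.

We use complex directions of incidence, a familiar tool in fixed energy
scattering. The data then equal the Fourier--Laplace transform of the unknown
plus a quadratic form of the resolvent. The spectral theorem alone controls
that form, and this gives the support theorem. For generic uniqueness, we add
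to the medium a small oscillating layer, which turns complex plane waves into
sources on a hyperplane. Reference scatterers have been used in phaseless
problems, see e.g.\ \cite{AS}, where they are known in advance. Here the second
medium is not assumed to contain the layer. The estimate behind the support
theorem forces it to do so, up to a negligible error.

Section~\ref{sec_abs}, which is independent of the rest, treats the abstract
problem. The results on backscattering are stated in section~\ref{sec_res}, and
proved in sections~\ref{sec_supp}, \ref{sec_gen} and \ref{sec_stab}.

\section{The abstract problem. Optimal exponents}\label{sec_abs}
Consider continuously embedded Banach spaces
$\K\subset\B_1''\subset\B_1\subset\B_1'$ and $\B_2''\subset\B_2'\subset\B_2$
such that
\begin{equation}\label{int}
\|h\|_{\B_1}\le C\|h\|_{\B_1'}^{\mu_1}\|h\|_{\B_1''}^{1-\mu_1},\qquad
\|u\|_{\B_2'}\le C\|u\|_{\B_2}^{\mu_2}\|u\|_{\B_2''}^{1-\mu_2},
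\end{equation}
with $\mu_1,\mu_2\in(0,1]$. Set $\mu=\mu_1\mu_2$. Let $\A$ map a neighborhood
of $f_0$ in $\B_1$ to $\B_2$, with differential $A_f$ at $f$. Assume that,
uniformly for $\|f-f_0\|_\K$ small,
\begin{equation}\label{lin}
\|h\|_{\B_1'}\le C\|A_fh\|_{\B_2'},\qquad
\|A_fh\|_{\B_2''}\le C\|h\|_{\B_1''},\qquad h\in\B_1''.
\end{equation}
This is the setting of \cite[Theorem~2(b)]{SU09}. We linearize at the midpoint
of the two unknowns, and assume that for some $r\in[2,3]$,
\begin{equation}\label{mid}
\|\A(f+h/2)-\A(f-h/2)-A_fh\|_{\B_2}\le C\|h\|_{\B_1}^r
\end{equation}
for $f-f_0$ and $h$ small in $\K$. The quadratic remainder estimate used in
\cite{SU09} gives \eqref{mid} with $r=2$. The vector on the left equals
$\int_0^{1/2}(A_{f+th}+A_{f-th}-2A_f)h\,\dd t$, so we can take $r=2+\alpha$ if
$\A\in C^{2,\alpha}$, and $r=3$ if $\A$ is smooth.

We show first that uniqueness can fail when $\mu<1/r$.

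\begin{example}\label{ex1}
Let $h^\ell$ be the space of real sequences with norm
$(\sum k^{2\ell}x_k^2)^{1/2}$. Take $\B_1=h^0$, $\B_1'=h^{-1}$,
$\K=\B_1''=h^\ell$ with $\ell>0$, and $\B_2=\B_2'=\B_2''=h^0\oplus h^0$. Then
\eqref{int} holds with $\mu_1=\ell/(1+\ell)$, $\mu_2=1$. The map
\[
[\A(x)]_k=\big(x_k^2,\ x_k|x_k|^{r-1}-x_k/k\big)
\]
satisfies \eqref{mid}. Its differential multiplies the $k$-th entry by
$(2x_k,\,r|x_k|^{r-1}-1/k)$. If the second component is less than $1/(2k)$ in
absolute value, then $|x_k|\ge(2rk)^{-1/(r-1)}\ge1/(6k)$. Hence \eqref{lin}
holds. The two sequences whose only non-zero entry is
$x_k=\pm k^{-1/(r-1)}$ have the same image. They tend to $0$ in $\K$ as
$k\to\infty$ if $\ell<1/(r-1)$, that is, if $\mu<1/r$. For $r=3$ the map is a
polynomial, so no further regularity can lower the threshold $1/3$.
\end{example}

\begin{theorem}\label{thm_abs}
Assume \eqref{int}, \eqref{lin}, \eqref{mid}, and let $\mu\ge1/r$. Then there
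is $\eps>0$ such that
\[
\|f_1-f_2\|_{\B_1}\le C\|\A(f_1)-\A(f_2)\|_{\B_2}^{\mu}
\quad\text{if }\|f_j-f_0\|_\K\le\eps,\ j=1,2.
\]
\end{theorem}

\begin{proof}
Set $f=(f_1+f_2)/2$, $h=f_1-f_2$. By \eqref{int} and \eqref{lin},
$\|h\|_{\B_1}\le C\|A_fh\|_{\B_2}^\mu\|h\|_{\B_1''}^{1-\mu}$. Since
$\|h\|_{\B_1''}\le C\eps$, we get from \eqref{mid}
\[
\|h\|_{\B_1}^{1/\mu}\le C\eps^{1/\mu-1}
\big(\|\A(f_1)-\A(f_2)\|_{\B_2}+\|h\|_{\B_1}^r\big).
\]
As $r\ge1/\mu$, the last term contributes at most
$C\eps^{r-1}\|h\|_{\B_1}^{1/\mu}$, and is absorbed for small $\eps$.
\end{proof}

\section{The inverse backscattering problem. Main results}\label{sec_res}
Let $n\ge2$, and let $s$ be the smallest integer greater than $n/2+2$. For the
equation $(\partial_t^2-c^2\Delta)u=0$ in $\R^n$, we write $c^{-2}=1+q$ and
assume that $q$ belongs to
\[
\Q=\{q\in H^s(\R^n);\ q\text{ is real and compactly supported, }q>-1\}.
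\]
We use the bilinear pairing $\langle f,g\rangle=\int fg\,\dd x$, and set
$e_\zeta(x)=e^{\zeta\cdot x}$ for $\zeta\in\CC^n$. The product
$\zeta\cdot\zeta$ is bilinear as well.

The operator $L=-c^2\Delta$ with domain $H^2$ is self-adjoint, non-negative and
injective in $L^2(c^{-2}\dd x)$. Therefore
\[
R_q(z)=(-\Delta-z(1+q))^{-1}=(L-z)^{-1}c^2,\qquad z\notin[0,\infty),
\]
satisfies
\begin{equation}\label{res}
\|R_q(z)\|_{L^2\to L^2}\le C/\dist(z,[0,\infty)).
\end{equation}
It is symmetric with respect to $\langle\cdot,\cdot\rangle$. We recall the
limiting absorption principle: $R_q(z):L^2_\comp\to L^2_\loc$ extends
continuously from either side to $z=\lambda^2$, $\lambda>0$. This follows from
the unique solvability of the Lippmann--Schwinger equation, see e.g.\
\cite[Ch.~8]{CK}. We denote the limits by $R_q(\lambda^2\pm\ii0)$.

For $\lambda>0$, $\theta\in S^{n-1}$ and $\zeta=\ii\lambda\theta$, set
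\[
u_q=e_\zeta+\lambda^2R_q(\lambda^2+\ii0)(qe_\zeta),\qquad
b_q(\lambda,\theta)=\langle qe_\zeta,u_q\rangle.
\]
Then $u_q$ is the distorted plane wave, and $b_q$ is the backscattering
amplitude $a(\lambda,-\theta,\theta)$, up to a non-zero factor depending on $n$
and $\lambda$ only. The linearization of $q\mapsto b_q$ is
\[
A_qf(\lambda,\theta)=\int fu_q^2\,\dd x.
\]
By a Neumann series, $b_q$ and $A_qf$ depend continuously on $q$ and $f$ in the
sup norm, locally uniformly in $(\lambda,\theta)$, if the supports stay in a
fixed ball.

\begin{theorem}\label{thm_supp}
Let $q,\tilde q\in\Q$ and $b_q=b_{\tilde q}$. Then $\supp q$ and
$\supp\tilde q$ have the same convex hull. In particular, if $b_q=0$, then
$c\equiv1$.
\end{theorem}

\begin{definition}
We call $q\in\Q$ globally determined if $\tilde q\in\Q$ and $b_{\tilde q}=b_q$
imply $\tilde q=q$. We call it linearly determined if $A_q$ is injective on the
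real compactly supported functions in $H^{s+2}(\R^n)$.
\end{definition}

For $\rho>0$ and $k\in\{s,s+1,\dots,\infty\}$, let $X_\rho^k$ be the set of all
$q\in\Q\cap C^k$ supported in $\overline{B(0,\rho)}$, with the $C^k$ topology.
It is a Baire space.

\begin{theorem}\label{thm_gen}\

(a) For any $r_0>0$ there is a real $p\in C_0^\infty(B(0,r_0))$, supported in
$\{x_1\le0\}$, with the following property. Let $q_0\in\Q$ be supported in
$\{x_1<0\}$, let $\eps\neq0$ be real, and assume that $q=q_0+\eps p>-1$. Then
$q$ is globally and linearly determined.

(b) The set $\mathcal G_\rho^k$ of all $q\in X_\rho^k$ that are globally and
linearly determined is a dense $G_\delta$ subset of $X^k_\rho$, and it contains
$0$.
\end{theorem}

Our stability estimate requires a geometric condition. For smooth $c$ and
$y\perp\theta$, let $\gamma_{y,\theta}(t)$ be the geodesic of $c^{-2}\dd x^2$
that equals $y+t\theta$ for $t\ll0$. Set
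$\Psi_\theta(y+t\theta)=\gamma_{y,\theta}(t)$. We say that $q\in X_\rho^\infty$
has \emph{no caustics} if the metric is non-trapping and, for some ball
$B'=B(0,\rho')$ with $\rho'>\rho$, each map
$\Psi_\theta:\Psi_\theta^{-1}(B')\to B'$ is a diffeomorphism. This condition is
open, and holds for $q=0$.

\begin{theorem}\label{thm_stab}
Let $q\in\mathcal G_\rho^\infty$ have no caustics, and let $0<\mu<1$. There is
$k=k(n,\mu)$ such that for any $M>0$ there is $C>0$ with
\begin{equation}\label{stab}
\|\tilde c-c\|_{L^\infty}\le C\Big(\sup_{\lambda\ge1,\ \theta\in S^{n-1}}
|(b_{\tilde q}-b_q)(\lambda,\theta)|\Big)^\mu
\end{equation}
for all $\tilde q\in\Q$ supported in $\overline{B(0,\rho)}$ with
$\|\tilde q\|_{H^k}\le M$ and $1+\tilde q\ge1/M$.
\end{theorem}

\begin{theorem}\label{thm_pot}
Theorem~\ref{thm_supp}, and Theorem~\ref{thm_gen} with linear determination
omitted, hold for the backscattering amplitude of $-\Delta+q$. Here $\Q$ is
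replaced by the set of all real compactly supported $q\in H^s(\R^n)$, and the
condition $q>-1$ is dropped.
\end{theorem}

\begin{remark}
By analyticity, see Lemma~\ref{lem_cont}, the uniqueness statements need the
data only on a non-empty open set of $(\lambda,\theta)$. In the time domain,
however, we use the scattering kernel for all times, while \cite{SU09} uses a
finite interval. Also, the constant in \eqref{stab} depends on $c$.
\end{remark}

\section{Complex directions and the support theorem}\label{sec_supp}
We treat the non-linear and the linear problem together. In this section and in
section~\ref{sec_a}, $q\in\Q$, $f$ is real and compactly supported, and one of
the following holds:
\begin{equation}\label{null}
\begin{aligned}
\kappa=1:&\qquad q+f\in\Q,\quad b_{q+f}=b_q;\\
\kappa=0:&\qquad f\in H^{s+2},\quad A_qf=0.
\end{aligned}
\end{equation}
Both conditions are invariant under rigid motions. Set $q'=q+\kappa f$,
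$m=2-\kappa$ and $\sigma=s+2-2\kappa$. Then $f\in H^\sigma$ and
$\sigma>n/2+2m$. Let
\[
W(z)=zR_q(z)fR_{q'}(z).
\]
If $\kappa=1$, then $W=R_{q'}-R_q$. Thus $W$ is symmetric in both cases. Define
\begin{equation}\label{Phi}
\Phi(z,\zeta)=\langle f,e_{2\zeta}\rangle
+z\langle qe_\zeta,W(z)qe_\zeta\rangle
+z\langle fe_\zeta,R_{q'}(z)(2q+\kappa f)e_\zeta\rangle.
\end{equation}
This function is entire in $\zeta$ and holomorphic in $z\notin[0,\infty)$.

\begin{lemma}\label{lem_cont}
If $z=-\zeta\cdot\zeta\notin[0,\infty)$, then $\Phi(z,\zeta)=0$. If
$-\zeta\cdot\zeta=\lambda^2>0$, then $\Phi(\lambda^2\pm\ii0,\zeta)=0$ for both
signs.
\end{lemma}

\begin{proof}
Expanding the definitions, we see that $\Phi(\lambda^2+\ii0,\ii\lambda\theta)$
equals $b_{q+f}-b_q$ if $\kappa=1$, and $A_qf$ if $\kappa=0$. For
$\theta\in S^{n-1}$, the function $\lambda\mapsto\Phi(\lambda^2,\ii\lambda\theta)$
is therefore holomorphic for $\Im\lambda>0$, and extends continuously by zero
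to $\lambda>0$. Hence it vanishes identically.

Now fix $\lambda$ with $\Im\lambda>0$. The entire function
$\theta\mapsto\Phi(\lambda^2,\ii\lambda\theta)$ vanishes on $S^{n-1}$, which is
a totally real submanifold of maximal dimension of the connected complex
manifold $\{\theta\in\CC^n;\ \theta\cdot\theta=1\}$. It then vanishes on the
whole manifold. Each $\zeta$ with $-\zeta\cdot\zeta\notin[0,\infty)$ has the
form $\ii\lambda\theta$ with such $\lambda$ and $\theta$. This proves the first
claim. For the second, apply the first to $(1\pm\ii t)\zeta$ and let
$t\downarrow0$.
\end{proof}

For compactly supported real $g$, set
\[
N_g(\tau)=\int g^2e^{\tau x_1}\,\dd x.
\]
The point of the next estimate is that its left side is linear in $f$, its
right side is quadratic in $q$, and the two weights are the same.

\begin{proposition}\label{pr_key}
Assume \eqref{null}, and let $\supp q\subset\{x_1\le0\}$. Then
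$\supp f\subset\{x_1\le0\}$, and there are $C,\delta>0$ such that
\begin{equation}\label{key}
\|fe^{\tau x_1}\|_{H^{-\sigma}}\le C\big(N_q(\tau)+e^{-\delta\tau}\big),
\qquad\tau\ge1.
\end{equation}
\end{proposition}

\begin{proof}
Let $\tau\ge1$, $\xi\in\R^n$, $\xi_1\ne0$. Take
$2\zeta=(\tau,0,\dots,0)-\ii\xi$ and $z=-\zeta\cdot\zeta$, so that
\[
4z=|\xi|^2-\tau^2+2\ii\tau\xi_1.
\]
If $|\xi|\le\tau$, then $\Re z\le0$ and $\dist(z,[0,\infty))=|z|$. If
$|\xi|>\tau$, then $|z|/|\Im z|\le|\xi|^2/(\tau|\xi_1|)$. In both cases
\eqref{res} gives
\begin{equation}\label{zR}
\|zR_q(z)\|+\|zR_{q'}(z)\|\le C(1+|\xi|^2)/|\xi_1|.
\end{equation}
Here and below, $C$ is independent of $\tau$ and $\xi$. It follows that
$\|zW(z)\|\le C\big((1+|\xi|^2)/|\xi_1|\big)^m$.

Set $g=fe^{\tau x_1}$. Then $\langle f,e_{2\zeta}\rangle=\hat g(\xi)$, while
$\|fe_\zeta\|_{L^2}^2=N_f(\tau)$ and $\|qe_\zeta\|_{L^2}^2=N_q(\tau)$. By
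Lemma~\ref{lem_cont},
\[
|\xi_1|^m|\hat g(\xi)|\le C(1+|\xi|^2)^m\big(N_f(\tau)+N_q(\tau)\big).
\]
Since $\sigma>n/2+2m$, this yields
$\|\partial_1^mg\|_{H^{-\sigma}}\le C(N_f+N_q)$. To remove the derivatives,
write $x=(x_1,x')$. Choose $\chi\in C_0^\infty(\R)$ such that $\chi(x_1)=1$ near
$\supp f$, and set
\[
J\varphi(x)=\chi(x_1)\int_{-\infty}^{x_1}\chi(t)\varphi(t,x')\,\dd t.
\]
The operator $J$ is bounded on $H^\sigma$, and $\partial_1J\varphi=\varphi$ near
$\supp f$. Thus
$\langle g,\varphi\rangle=(-1)^m\langle\partial_1^mg,J^m\varphi\rangle$, and
\begin{equation}\label{k1}
\|g\|_{H^{-\sigma}}\le C_0\big(N_f(\tau)+N_q(\tau)\big).
\end{equation}

Next we absorb $N_f=\langle f,g\rangle$. Let $h$ be any number with
$\supp f\subset\{x_1\le h\}$. Set $\chi_\delta=\chi_0((x_1-h)/\delta)$, where
$\chi_0$ is smooth, $0\le\chi_0\le1$, $\chi_0(t)=1$ for $t\ge-1$, and
$\chi_0(t)=0$ for $t\le-2$. Let $S_\delta=\{x_1>h-2\delta\}$, $0<\delta<1$.
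Since $f=0$ for $x_1>h$, the Poincar\'e inequality in $x_1$ gives
\[
\|\partial^\alpha f\|_{L^2(S_\delta)}\le
(2\delta)^{\sigma-|\alpha|}\|f\|_{H^\sigma(S_\delta)},\qquad|\alpha|\le\sigma.
\]
By the Leibniz rule,
$\|\chi_\delta f\|_{H^\sigma}\le C\|f\|_{H^\sigma(S_\delta)}$, which tends to
$0$ with $\delta$. Fix $\delta$ so that
$C_0\|\chi_\delta f\|_{H^\sigma}\le1/2$. Then by \eqref{k1},
\[
N_f\le\langle\chi_\delta f,g\rangle+\|f\|_{L^2}^2e^{\tau(h-\delta)}
\le\tfrac12(N_f+N_q)+\|f\|_{L^2}^2e^{\tau(h-\delta)},
\]
that is,
\begin{equation}\label{k2}
N_f(\tau)\le N_q(\tau)+Ce^{\tau(h-\delta)},\qquad\tau\ge1.
\end{equation}

If $f\ne0$, take for $h$ the maximum of $x_1$ on $\supp f$. Then
$\tau^{-1}\log N_f(\tau)\to h$ as $\tau\to\infty$, while $N_q$ is bounded. By
\eqref{k2}, $h\le0$. We may therefore use \eqref{k2} with $h=0$, and then
\eqref{k1} gives \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_supp}]
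Apply Proposition~\ref{pr_key} to $f=\tilde q-q$ after a rigid motion. It shows
that every closed half-space containing $\supp q$ contains $\supp\tilde q$. Now
exchange $q$ and $\tilde q$. The last statement follows because $b_0=0$.
\end{proof}

\section{Generic global uniqueness}\label{sec_gen}
\subsection{An oscillating layer}
Let $\Gamma=\{x'\in\R^{n-1};\ |x'|<r_0/2\}$, and let $\V\subset H^{-2}(\R^n)$ be
the real vector space of the distributions
\[
\nu=g(x')\delta_0(x_1)+g^*(x')\delta_0'(x_1),\qquad
g,g^*\in C_0^\infty(\Gamma;\R),
\]
where $\delta_0$ is the Dirac mass. Since $H^{-2}$ is separable, there is a
sequence $\nu_j\in\V$, with coefficients $g_j,g_j^*$, such that each $\nu\in\V$
is the $H^{-2}$ limit of a subsequence.

Fix a real $\omega\in C_0^\infty((-2,-1))$ with $\int\omega=1$. For $\tau_j$ to
be chosen, set $a_j=e^{-\sqrt{\tau_j}}$, $\zeta_j=(\tau_j,\ii\tau_j,0,\dots,0)$,
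and
\begin{align*}
w_j&=g_j(x')\,\tau_j\omega(\tau_jx_1)+g_j^*(x')\,\tau_j^2\omega'(\tau_jx_1),\\
p_j&=2a_jw_je^{-\tau_jx_1}\cos(\tau_jx_2).
\end{align*}
Then $a_j^{-1}p_je_{\zeta_j}=w_j+w_je^{2\ii\tau_jx_2}$.

Keep $j$ fixed and let $\tau_j\to\infty$. Since $w_j$ is a mollification of
$\nu_j$ in $x_1$, it tends to $\nu_j$ in $H^{-2}$. Integrating first in $\xi_1$,
we get
\[
\|w_je^{2\ii\tau_jx_2}\|_{H^{-2}}^2\le
C\int\frac{|\hat g_j(\xi')|^2+|\hat g_j^*(\xi')|^2}
{1+|\xi_2+2\tau_j|}\,\dd\xi'\to0.
\]
Also, each $C^k$ norm of $p_j/a_j$ grows at most like a power of $\tau_j$. We
can therefore choose $\tau_1>\max(2,4/r_0)$, and then
$\tau_j\ge4\tau_{j-1}^2$ inductively, so that
\begin{equation}\label{pj}
\|p_j\|_{C^j}\le a_j^{3/4},\qquad
\|a_j^{-1}p_je_{\zeta_j}-\nu_j\|_{H^{-2}}\le1/j.
\end{equation}
The $p_j$ are supported in the disjoint slabs $-2/\tau_j<x_1<-1/\tau_j$. The sum
$p=\sum p_j$ belongs to $C_0^\infty(B(0,r_0))$ and is supported in
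$\{x_1\le0\}$.

\begin{lemma}\label{lem_src}
Let $q=q_0+\eps p$ be as in Theorem~\ref{thm_gen}(a), and assume \eqref{null}.
Then, as $j\to\infty$,
\[
\|a_j^{-1}qe_{\zeta_j}-\eps\nu_j\|_{H^{-2}}\to0,\qquad
\|a_j^{-1}fe_{\zeta_j}\|_{H^{-\sigma}}\to0.
\]
\end{lemma}

\begin{proof}
For large $j$, the uniformly bounded functions $q_0+\eps\sum_{i<j}p_i$ are
supported in $\{x_1\le-1/\tau_{j-1}\}$. There we have
$e^{\tau_jx_1}\le e^{-2\sqrt{\tau_j}}=a_j^2$. Moreover,
$|\sum_{i>j}p_i|\le a_{j+1}^{3/4}\le e^{-3\tau_j/2}\le a_j^2$. Thus
\[
|q-\eps p_j|\,e^{\tau_jx_1}\le Ca_j^2.
\]
With \eqref{pj}, this proves the first claim, and also shows that
$N_q(\tau_j)\le Ca_j^{3/2}$. Multiplication by $e^{\ii\tau_jx_2}$ has norm
$O(\tau_j^\sigma)$ on $H^{-\sigma}$. Hence, by \eqref{key},
\[
\|fe_{\zeta_j}\|_{H^{-\sigma}}\le
C\tau_j^\sigma\big(a_j^{3/2}+e^{-\delta\tau_j}\big)=o(a_j).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm_gen}(a)}\label{sec_a}
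Let $q=q_0+\eps p$ and assume \eqref{null}. We have to show that $f=0$. By
Proposition~\ref{pr_key}, both $q$ and $f$ vanish in $\Omega=\{x_1>0\}$.

\emph{Step 1: the jump across the spectrum.} Fix $\lambda>0$, and set
\[
E=R_{q'}(\lambda^2+\ii0)-R_{q'}(\lambda^2-\ii0),\qquad
D=W(\lambda^2+\ii0)-W(\lambda^2-\ii0).
\]
These are symmetric operators $L^2_\comp\to L^2_\loc$, and
\begin{equation}\label{ED}
(\Delta+\lambda^2(1+q'))E=0,\qquad(\Delta+\lambda^2(1+q))D=-\lambda^2fE.
\end{equation}
Since $q'\in H^s$ and $s>n/2$, elliptic regularity shows that
$E:L^2_\comp\to H^{s+2}_\loc$ is continuous. By symmetry, $E$ extends to a
continuous map $H^{-s-2}_\comp\to L^2_\loc$. The extension still satisfies
\eqref{ED}, so we can use elliptic regularity once more. The same argument
applies to $D$. Thus
\begin{equation}\label{map}
E:H^{-s-2}_\comp\to H^{s+2}_\loc,\qquad D:H^{-2}_\comp\to H^2_\loc
\end{equation}
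are continuous.

Subtract the two identities $\Phi(\lambda^2\pm\ii0,\zeta)=0$ of
Lemma~\ref{lem_cont}. The first term of \eqref{Phi} cancels, and we get
\begin{equation}\label{jump}
\langle qe_\zeta,Dqe_\zeta\rangle+
\langle fe_\zeta,E(2q+\kappa f)e_\zeta\rangle=0
\quad\text{if }-\zeta\cdot\zeta=\lambda^2.
\end{equation}
Take $\zeta=(\tau_j,\ii(\tau_j^2+\lambda^2)^{1/2},0,\dots,0)$. Then
$e_\zeta=e^{\ii t_jx_2}e_{\zeta_j}$ with real $t_j\to0$. Given $\nu\in\V$, pass
to a subsequence along which $\nu_j\to\nu$. By Lemma~\ref{lem_src},
$a_j^{-1}qe_\zeta\to\eps\nu$ in $H^{-2}$ and $a_j^{-1}fe_\zeta\to0$ in
$H^{-s-2}$, with supports in a fixed ball. Divide \eqref{jump} by $a_j^2$ and use
\eqref{map} to get $\langle\nu,D\nu\rangle=0$. By polarization,
\begin{equation}\label{pol}
\langle\nu',D\nu\rangle=0,\qquad\nu,\nu'\in\V.
\end{equation}

\emph{Step 2: unique continuation.} By \eqref{ED}, each $v$ in the range of $D$
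solves $(\Delta+\lambda^2)v=0$ in $\Omega$. Suppose also that
$\langle\nu',v\rangle=0$ for all $\nu'\in\V$. Then $v\in H^2_\loc$ has zero
Cauchy data on $\{0\}\times\Gamma$. The extension of $v|_\Omega$ by zero solves
the same equation near that set, and is therefore analytic there. Hence $v=0$
in $\Omega$.

By \eqref{pol}, this applies to $v=D\nu$. For $\varphi\in C_0^\infty(\Omega)$ we
then have $\langle\nu,D\varphi\rangle=\langle\varphi,D\nu\rangle=0$ for all
$\nu\in\V$, so it applies to $v=D\varphi$ as well. We conclude that for every
$\lambda>0$,
\begin{equation}\label{D0}
\langle\psi,D\varphi\rangle=0,\qquad\varphi,\psi\in C_0^\infty(\Omega).
\end{equation}
For $\kappa=1$, this says that the two Green functions have the same imaginary
part in $\Omega\times\Omega$. Data of that kind appear in passive imaging
\cite{AHN}.

\emph{Step 3: removing the cut.} For such $\varphi$ and $\psi$, set
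\[
F(z)=z\langle\psi,W(z)\varphi\rangle
=\langle zR_q(z)\psi,\,f\,zR_{q'}(z)\varphi\rangle.
\]
By \eqref{D0} and Morera's theorem, $F$ is holomorphic in $\CC\setminus\{0\}$.
By \eqref{res}, $|F(z)|^{1/3}\le C(|z|/|\Im z|)^{2/3}$. The mean of the right
side over the disk $|z-z_0|<|z_0|/2$ is bounded independently of $z_0\neq0$.
Since $|F|^{1/3}$ is subharmonic, $F$ is bounded, and hence constant. As
$z\to-\infty$, we have $-zR_q(z)\psi\to c^2\psi=\psi$ in $L^2$, and likewise
$-zR_{q'}(z)\varphi\to\varphi$. The constant is thus
$\langle\psi,f\varphi\rangle=0$, and
\begin{equation}\label{orth}
\langle R_q(z)\psi,fR_{q'}(z)\varphi\rangle=0,\qquad z<0.
\end{equation}

\emph{Step 4: the zero frequency limit.} Let $G$ be the standard fundamental
solution of $-\Delta$. Take $\psi=\partial_1^2\psi_0$ with
$\psi_0\in C_0^\infty(\Omega)$. Then $v=G*\psi$ is in $H^2$, because
$\hat v=-\xi_1^2|\xi|^{-2}\hat\psi_0$. As $L$ is injective, the spectral theorem
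gives
\[
R_q(z)\psi=(L-z)^{-1}Lv\to v\quad\text{in $L^2$, as }z\uparrow0.
\]
We do the same with $\varphi$ and $q'$. Then \eqref{orth} yields
\[
\int f(x)\,\partial_1^2G(x-y)\,\partial_1^2G(x-\tilde y)\,\dd x=0,
\qquad y,\tilde y\in\Omega.
\]
By analyticity, this holds for all $y,\tilde y$ outside a closed ball containing
$\supp f$. By Green's formula on a larger sphere,
$\int f\,\partial_1^2v\,\partial_1^2\tilde v\,\dd x=0$ for any two entire
harmonic functions $v$, $\tilde v$.

We finish with the exponentials of Calder\'on \cite{Cal}. Given $\xi\in\R^n$
with $\xi_1\ne0$, choose $\xi^\perp\perp\xi$ of the same length. Take
$v=e_\zeta$, $\tilde v=e_{\tilde\zeta}$, where $2\zeta=\xi^\perp-\ii\xi$ and
$2\tilde\zeta=-\xi^\perp-\ii\xi$. The first components of $\zeta$ and
$\tilde\zeta$ are non-zero, so $\hat f(\xi)=0$. Therefore $f=0$.\qed

\subsection{Proof of Theorem~\ref{thm_gen}(b)}
For $M=1,2,\dots$, the sets
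\begin{align*}
K_M&=\{\tilde q\in\Q;\ \|\tilde q\|_{H^s}\le M,\
\supp\tilde q\subset\overline{B(0,M)},\ 1+\tilde q\ge1/M\},\\
K_M'&=\{f\text{ real};\ \|f\|_{H^{s+2}}\le M,\
\supp f\subset\overline{B(0,M)},\ \|f\|_{L^\infty}=1\}
\end{align*}
are compact in the sup norm. Let $Z_M$ consist of those $q\in X_\rho^k$ for
which $b_{\tilde q}=b_q$ for some $\tilde q\in K_M$ with
$\|\tilde q-q\|_{L^\infty}\ge1/M$. Let $Z_M'$ consist of those $q\in X_\rho^k$
for which $A_qf=0$ for some $f\in K_M'$. By compactness and the continuity of
$b_q$ and $A_qf$, these sets are closed. Their union is the complement of
$\mathcal G_\rho^k$, which is therefore a $G_\delta$ set.

By dilation, the $q_0\in X_\rho^k$ supported in the open ball are dense. For
such a $q_0$, choose $\rho_0<\rho$ with $\supp q_0\subset B(0,\rho_0)$. Apply
part (a) with the origin moved to $(\rho_0,0,\dots,0)$ and with
$r_0=\rho-\rho_0$. It gives $q_0+\eps p\in\mathcal G_\rho^k$ for all small
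$\eps\ne0$, which proves the density. Finally, $0\in\mathcal G_\rho^k$ by
Theorem~\ref{thm_supp} and the formula $A_0f=\hat f(-2\lambda\theta)$.\qed

\subsection{Proof of Theorem~\ref{thm_pot}}
Now $\kappa=1$, $R_q(z)=(-\Delta+q-z)^{-1}$, $W=R_{q'}-R_q$, and
$u_q=e_\zeta-R_q(\lambda^2+\ii0)(qe_\zeta)$. In \eqref{Phi}, the two explicit
factors $z$ are replaced by $-1$. The resolvents have finitely many negative
poles, so Lemma~\ref{lem_cont} holds away from them with the same proof. In
place of \eqref{zR} we use
\[
\|R_q(z)\|+\|R_{q'}(z)\|\le2/|\Im z|=4/(\tau|\xi_1|).
\]
Also, $D$ is the difference of two operators of the same type as $E$. With
these changes, the proofs of Proposition~\ref{pr_key}, Theorem~\ref{thm_supp},
Lemma~\ref{lem_src} and \eqref{D0} go through, as does the deduction of (b)
from (a).

It remains to replace Steps 3 and 4. Consider the difference of the spectral
measures of $-\Delta+q'$ and $-\Delta+q$, tested against
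$\varphi,\psi\in C_0^\infty(\Omega)$. By \eqref{D0} and Stone's formula, it
vanishes on $(0,\infty)$. Hence it is carried by a finite set of eigenvalues.
All its moments vanish, because both operators act on $C_0^\infty(\Omega)$ as
$-\Delta$. It is therefore zero, and the kernel of $W(z)$ vanishes on
$\Omega\times\Omega$. By analyticity in each variable, the two outgoing Green
functions agree outside a ball, at every $\lambda>0$. Their asymptotics at
infinity show that the full scattering amplitudes agree. The high energy limit
of the full amplitude at fixed momentum transfer gives the Fourier transform of
the potential, see e.g.\ \cite[Ch.~3]{Mel}. Thus $q'=q$.\qed

\section{Global H\"older stability}\label{sec_stab}
We now prove Theorem~\ref{thm_stab}. The local part follows the scheme of
\cite{SU09}, with the interpolation carried out by a frequency cut-off. The
injectivity of the linearization comes from Theorem~\ref{thm_gen}, not from
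smallness.

We use two classical facts about smooth non-trapping speeds
\cite[Chs.~X, XI]{Va}. First, for $\chi\in C_0^\infty(\R^n)$,
\begin{equation}\label{nt}
\|\chi R_q(\lambda^2+\ii0)\chi\|_{L^2\to L^2}\le C/\lambda,\qquad\lambda\ge1.
\end{equation}
Second, $u_q$ is given by geometric optics. When there are no caustics, this
means that, uniformly on compact subsets of $B'\times S^{n-1}$,
\begin{equation}\label{go}
u_q=e^{\ii\lambda\phi(x,\theta)}\alpha(x,\theta,\lambda)+O(\lambda^{-\infty}),
\end{equation}
where $\phi(\gamma_{y,\theta}(t),\theta)=t$, and $\alpha$ is a classical symbol
of order $0$ in $\lambda$ with a non-vanishing leading term. Set
$\eta=2\lambda\theta$, and extend $\phi$ to be homogeneous of degree $1$ in its
second argument.

\begin{proposition}\label{pr_lin}
Let $q\in\mathcal G_\rho^\infty$ have no caustics. Then, for real $f$ supported
in $\overline{B(0,\rho)}$, any integer $k\ge0$, and $\lambda\ge1$,
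\begin{equation}\label{linest}
\|f\|_{L^2}\le C\|A_qf\|_{L^2(|\eta|>2)},\qquad
|A_qf(\lambda,\theta)|\le C_k\lambda^{-k}\|f\|_{H^k}.
\end{equation}
\end{proposition}

\begin{proof}
The second estimate follows from \eqref{go} by integration by parts, since
$\partial_x\phi\ne0$.

For the first, let
$Tf(\eta)=\int e^{\ii\phi(x,\eta)}\alpha^2\chi f\,\dd x$, cut off smoothly near
$\eta=0$. Here $\chi\in C_0^\infty(B')$ equals $1$ near $\overline{B(0,\rho)}$.
Differentiating the eikonal equation $c|\partial_x\phi|=|\eta|$ in $\eta$, we
find
\[
\frac{\dd}{\dd t}\,\partial_\eta\phi(\gamma_{y,\theta}(t),\eta)=\theta.
\]
Before the ray meets $\overline{B(0,\rho)}$, we have $\partial_\eta\phi=x$. Thus
$\partial_\eta\phi(\cdot,\eta)=\Psi_\theta^{-1}$, which is a diffeomorphism of
$B'$ onto its image. Up to a Fourier transform, $T$ is therefore a Fourier
integral operator of order $0$ associated with an injective canonical
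transformation. It follows that $T$ is bounded on $L^2$, and $T^*T$ is a
pseudo-differential operator of order $0$, see \cite[\S25.3]{Ho}. By the
non-trapping assumption, every geodesic is one of the $\gamma_{y,\theta}$, up to
parametrization. So each non-zero covector over $B'$ has the form
$\partial_x\phi(x,\eta)$, and $T^*T$ is elliptic near $\overline{B(0,\rho)}$.

On $L^2(B(0,\rho))$, the operator $A_q-T$ has a kernel that is
$O(|\eta|^{-\infty})$, and is thus compact. Hence
$A_q:L^2(B(0,\rho))\to L^2(|\eta|>2)$ has a left inverse modulo compact
operators. In particular, its restriction to real functions has closed range.
Let $f$ be real, with $A_qf=0$ for $|\eta|>2$. Then $Tf$ decays rapidly, so
$T^*Tf$ is smooth, and $f\in C_0^\infty(\R^n)$ by ellipticity. Also, $A_qf=0$
for all $\lambda>0$ by analyticity. Since $q$ is linearly determined, $f=0$.
The open mapping theorem completes the proof.
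\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_stab}]
Choose $\beta>0$, and then an integer $k\ge s$, so that
\[
\beta\Big(\frac n2+1\Big)<1,\qquad\frac{1-\beta}{1+n\beta/2}\ge\mu,\qquad
\beta\Big(k-\frac n2\Big)>\frac n2.
\]
Note that $\beta<1/2$. Set $f=\tilde q-q$ and $t=\|f\|_{L^2}$, and let $d$ be
the supremum in \eqref{stab}. We may assume that $t>0$ and $d\le1$. Since
$\beta k>n/2$, Sobolev embedding and interpolation give
\begin{equation}\label{sob}
\|\tilde c-c\|_{L^\infty}\le C\|f\|_{L^\infty}\le Ct^{1-\beta}.
\end{equation}
By the resolvent identity,
\[
b_{\tilde q}-b_q=A_qf+
\lambda^2\langle fu_q,R_{\tilde q}(\lambda^2+\ii0)fu_q\rangle.
\]

Let $\Lambda=t^{-\beta}$, and suppose first that $t\le t_0$ with $t_0$ small.
Then $\Lambda\|f\|_{L^\infty}\le Ct^{1-2\beta}$ is small. A Neumann series shows
that \eqref{nt} holds for $\tilde q$ when $1\le\lambda\le\Lambda$, with a
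uniform constant. By \eqref{go}, $u_q$ is uniformly bounded on $B(0,\rho)$.
Hence $|A_qf|\le d+C\Lambda t^2$ for those $\lambda$. For $\lambda>\Lambda$ we
use the second estimate in \eqref{linest}. The first one then gives
\[
t\le C\Lambda^{n/2}d+C\Lambda^{n/2+1}t^2+C\Lambda^{n/2-k}.
\]
By the choice of $\beta$ and $k$, the last two terms are $o(t)$, and can be
absorbed if $t_0$ is small enough. So $t^{1+n\beta/2}\le Cd$, and \eqref{stab}
follows from \eqref{sob}.

The admissible $\tilde q$ with $t\ge t_0$ form a compact set in the sup norm.
On that set, the maximum of $|b_{\tilde q}-b_q|$ over $[1,2]\times S^{n-1}$ is a
continuous function of $\tilde q$. It does not vanish, because $q$ is globally
determined. Thus $d$ has a positive lower bound there, and \eqref{stab} holds
after increasing $C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHN} A.~D. Agaltsov, T.~Hohage and R.~G. Novikov, Monochromatic
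identities for the Green function and uniqueness results for passive imaging,
\emph{SIAM J. Appl. Math.} 78 (2018).

\bibitem{AS} T.~Aktosun and P.~E. Sacks, Inverse problem on the line without
phase information, \emph{Inverse Problems} 14 (1998).

\bibitem{Cal} A.~P. Calder\'on, On an inverse boundary value problem,
\emph{Seminar on Numerical Analysis and its Applications to Continuum Physics},
Soc. Brasil. Mat., Rio de Janeiro, 1980.

\bibitem{CK} D.~Colton and R.~Kress, \emph{Inverse Acoustic and Electromagnetic
Scattering Theory}, 4th ed., Springer, 2019.

\bibitem{ER} G.~Eskin and J.~Ralston, The inverse backscattering problem in
three dimensions, \emph{Comm. Math. Phys.} 124 (1989).

\bibitem{GL} Y.~Guo and X.~Liu, A quantitative direct sampling method for
inhomogeneities from multi-frequency backscattering measurements,
arXiv:2604.25583.

\bibitem{HKS} H.~Haddar, S.~Kusiak and J.~Sylvester, The convex back-scattering
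support, \emph{SIAM J. Appl. Math.} 66 (2005).

\bibitem{Ho} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential
Operators IV}, Springer, 1985.

\bibitem{HZZZ} G.~Hu, Y.~Zhang, T.~Zheng and J.~Zou, A Paley--Wiener-type
theorem with applications to inverse medium scattering for the Schr\"odinger
equation, arXiv:2610.39142.

\bibitem{Mel} R.~Melrose, \emph{Geometric Scattering Theory}, Cambridge Univ.
Press, 1995.

\bibitem{MU} R.~Melrose and G.~Uhlmann, Generalized backscattering and the
Lax--Phillips transform, \emph{Serdica Math. J.} 34 (2008).

\bibitem{MS} C.~Montalto and P.~Stefanov, Stability of coupled-physics inverse
problems with internal measurements, arXiv:1306.1978.

\bibitem{RU} Rakesh and G.~Uhlmann, Uniqueness for the inverse backscattering
problem for angularly controlled potentials, \emph{Inverse Problems} 30 (2014),
065005; arXiv:1307.0877.

\bibitem{St90} P.~Stefanov, A uniqueness result for the inverse back-scattering
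problem, \emph{Inverse Problems} 6 (1990).

\bibitem{St92} P.~Stefanov, Generic uniqueness for two inverse problems in
potential scattering, \emph{Comm. Partial Differential Equations} 17 (1992).

\bibitem{SU97} P.~Stefanov and G.~Uhlmann, Inverse backscattering for the
acoustic equation, \emph{SIAM J. Math. Anal.} 28 (1997).

\bibitem{SU09} P.~Stefanov and G.~Uhlmann, Linearizing non-linear inverse
problems and an application to inverse backscattering, \emph{J. Funct. Anal.}
256 (2009); arXiv:0809.0270.

\bibitem{Va} B.~R. Vainberg, \emph{Asymptotic Methods in Equations of
Mathematical Physics}, Gordon and Breach, 1989.

\bibitem{Wang} J.-N. Wang, Stability estimate for an inverse acoustic
backscattering problem, \emph{Inverse Problems} 14 (1998).

\end{thebibliography}
\end{document}
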